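\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}

\title{Smart kinetic walks with memory and SLE$_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smart kinetic self-avoiding walks on the hexagonal lattice whose turning probabilities depend on the recent steps and on the shape of the unexplored region near the tip. We assume that this dependence respects the symmetries of the lattice and is weaker than a constant that does not depend on the mesh. We prove that the chordal walk can be coupled with the percolation exploration process with a polynomially small error, uniformly over all domains. Its scaling limit is therefore SLE$_6$. We also prove that the full-plane walk converges to full-plane SLE$_6$, so that its exit distribution converges to harmonic measure. The proofs use an induction on scales and a discrete holomorphic observable of two points.
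\end{abstract}

\maketitle

\section{Introduction}
The smart kinetic walk was introduced by Kremer and Lyklema \cite{KL85} and by Weinrib and Trugman \cite{WT85} as a self-avoiding walk that can be grown forever. Each step is chosen uniformly among those that do not lead into a trap. On the hexagonal lattice this walk is the exploration process of critical site percolation. Its convergence to Schramm's SLE$_6$ \cite{Sch00} was proved by Smirnov \cite{Smi01} and by Camia and Newman \cite{CN07}. Jiang \cite{Jia14} treated the radial and full-plane walks.

These proofs depend on the identification with percolation, but the conclusion is expected to be universal. Kennedy \cite{Ken14} stated and tested the conjecture that the limit is SLE$_6$ on every regular lattice. Dai's simulations \cite{Dai16} on the square lattice indicate that the steps need not even be uniform. The exit distribution appears to converge to harmonic measure when the transition probabilities are left-right symmetric, and not otherwise. In this paper we prove universality of this kind on the hexagonal lattice, for all symmetric local rules close to the uniform one.

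Cardy's formula is known for some dependent percolation models \cite{CNS02,BCL10}. A recent preprint \cite{OAI26} treats Voronoi percolation, and \cite{Feng26} outlines an approach to the high-temperature Ising model. In all these models the curve is an interface of a random coloring that is given in advance. For our walks the law of a color depends on how the walk arrives at the hexagon. We therefore have no positive association, no color switching, no a priori crossing estimates, and no analogue of the reversibility in \cite{Jia14}.

Let $\cH$ be the hexagonal lattice. When a self-avoiding path arrives at a vertex, the hexagon \textit{ahead} is the one that contains this vertex but not the last edge. A hexagon is \textit{touched} if it shares a half-edge with the path, or lies outside the domain under consideration.

\begin{definition}
Fix an integer $\ell\geq1$, and suppose that the hexagon $x$ ahead is untouched. The \textit{view} consists of the last $\ell$ steps of the path and the set of hexagons that can be reached from $x$ in at most $\ell$ steps through untouched hexagons. A \textit{rule of range $\ell$} is a function $h$ from views to $[-1,1]$. It is \textit{symmetric} if it is invariant under the translations and rotations of $\cH$ and changes sign under the reflections of $\cH$.
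\end{definition}

A \textit{lattice domain} $\Omega$ is a finite union of hexagons bounded by a Jordan curve. Its marked points will be boundary vertices that belong to only one hexagon of $\Omega$.

\begin{definition}
Let $a,b$ be marked points of $\Omega$. Color the two arcs of $\partial\Omega$ between them so that a path entering at $a$ has blue on its left and yellow on its right. The \textit{chordal $h$-walk} enters at $a$. If the hexagon ahead is untouched, it is colored blue with probability $(1+h)/2$, where $h$ is evaluated at the current view, and yellow otherwise. The walk turns right if the color ahead is blue and left if it is yellow. It stops at $b$. The walk may be given a prescribed past, which enters its first views.
\end{definition}

The $0$-walk is the percolation exploration process. One symmetric rule is to repeat the previous turn with a fixed probability whenever there is a choice. Others attract the walk to its own past or repel it. Our first result is

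\begin{theorem}\label{thm1}
There is $\eta>0$, and for every $\ell$ there are $\varepsilon_\ell>0$ and $C_\ell<\infty$, with the following property. Let $h$ be a symmetric rule of range $\ell$ with $|h|\leq\varepsilon_\ell$. In any $(\Omega,a,b)$ of diameter at most $N$, the $h$-walk $\gamma$ and the percolation exploration process $\gamma^0$ can be coupled so that
$$\PP\big(d_\Omega(\gamma,\gamma^0)>C_\ell N^{1-\eta}\big)\leq C_\ell N^{-\eta}.$$
\end{theorem}

Here $d_\Omega$ is a distance that dominates the usual uniform distance between curves, see Section \ref{secpre}. Together with \cite{CN07}, this gives

\begin{corollary}\label{cor1}
Let $h$ be as in Theorem \ref{thm1} and let $D$ be a Jordan domain. Suppose the two boundary arcs of $\delta\Omega_\delta$ converge as curves to those of $(D,a,b)$ as $\delta\downarrow0$. Then the $h$-walk in $\Omega_\delta$, scaled by $\delta$, converges weakly to chordal SLE$_6$ in $D$ from $a$ to $b$.
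\end{corollary}

We next define the walk in the full plane.

\begin{definition}
The \textit{full-plane $h$-walk} starts with a half-edge from a mid-edge closest to $0$. If the hexagon ahead is untouched, it turns right with probability $(1+h)/2$ and left otherwise. If the hexagon ahead is touched, exactly one turn leaves a self-avoiding continuation to $\infty$, and the walk takes that turn.
\end{definition}

\begin{theorem}\label{thm2}
Let $h$ be as in Theorem \ref{thm1} and let $D$ be a Jordan domain containing $0$. As $\delta\downarrow0$, the full-plane $h$-walk on $\delta\cH$, stopped on $\partial D$, converges weakly to full-plane SLE$_6$ stopped on $\partial D$.
\end{theorem}

\begin{corollary}\label{cor2}
The law of the point where this walk first hits $\partial D$ converges to the harmonic measure of $D$ seen from $0$.
\end{corollary}

\begin{remark}
The reflection symmetry cannot be dropped, since a constant $h\neq0$ gives off-critical percolation. Our method needs $h$ to be small. It does not settle Kennedy's conjecture for the square lattice.
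\end{remark}

A bias at one hexagon typically changes a crossing probability at scale $N$ by about $N^{-5/4}$, and there are $N^2$ hexagons. Symmetry must therefore gain more than a factor $N^{-3/4}$. The coupling methods for arm events in \cite{GPS13,DGLZ24} gain an unspecified power. We obtain the bound $N^{-2-c}$ for a symmetric perturbation surrounded by ordinary percolation. For this we extend the observable of Khristoforov and Smirnov \cite{KhS21} to two points, using tails that pass over or under the interfaces as in \cite{IWWZ13,Fen20}. We then use the bound as the linear step of a renormalization argument.

The paper is organized as follows. Section \ref{secpre} collects known facts. Section \ref{secinf} defines the influence of a hexagon, and Section \ref{secdec} proves the bound just described. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{secchord} and \ref{secfull}.

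\section{Preliminaries}\label{secpre}
We identify hexagons with their centers, which form a triangular lattice of spacing $1$ containing $0$. The \textit{box} $B(z,r)$ is the set of hexagons within graph distance $r$ of $z$, and $B(r)=B(0,r)$. The letters $C,c$ denote positive constants, which are absolute unless they carry a subscript.

\subsection{The space of curves}
Weak convergence of curves refers to the distance
$$d(\gamma_1,\gamma_2)=\inf\sup_t|\gamma_1(t)-\gamma_2(t)|,$$
the infimum being over parametrizations. We define $d_\Omega\geq d$ by replacing $|z-w|$ with the least diameter of a path from $z$ to $w$ in $\Omega$.

For a simply connected $D\ni0$, let $f_D:\DD\to D$ be conformal with $f_D(0)=0$ and $f_D'(0)>0$. We write $D_k\to D$ if $f_{D_k}\to f_D$ locally uniformly (Carath\'eodory convergence). Marked points converge if their preimages do. Other base points are treated in the same way. By the Beurling estimate, a connected subset of $D$ whose diameter is small compared with $f_D'(0)$ has a small preimage.

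\subsection{Percolation}
We use the following facts about independent fair colorings.
\begin{enumerate}[(P1)]
\item An annulus of radii $r<R$ has a monochromatic crossing with probability at most $C(r/R)^c$. The probability of $k$ disjoint blue crossings is at most the $k$-th power of the probability of one, and for fixed $R/r$ the number of disjoint crossings has exponential tails. These are consequences of the RSW and BK inequalities \cite{Wer07}. The probability of a monochromatic crossing of a quadrilateral tends to $0$, uniformly, as its extremal length tends to $\infty$ \cite[Sections 2 and 4.2]{KS17}.
\item Four arms of alternating colors cross the annulus with probability at most $C(r/R)^{9/8}$, and six with probability at most $C(r/R)^{5/2}$. Indeed the exponents are $5/4$ and $35/12$ \cite{SW01,Nol08}.
\end{enumerate}

\subsection{SLE$_6$}
We refer to \cite{Law05} for chordal, radial and full-plane SLE$_6$. A \textit{half-disc} at a boundary point is a neighborhood of it cut off by a hyperbolic geodesic.
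\begin{enumerate}[(S1)]
\item Suppose that uniformly bounded domains $(\delta\Omega_\delta,a_\delta,b_\delta)$ converge to $(D,a,b)$, and that $a_\delta,b_\delta$ are close approximations in the sense of \cite{Kar18}. Then the exploration process converges to chordal SLE$_6$, jointly with its image in $\DD$. See \cite{Smi01,CN07} for Jordan domains and \cite{BCL10,KS17,Kar18} in general. A marked point is a close approximation if a path of vanishing diameter in $\delta\Omega_\delta$ joins it to a disc of fixed radius in $\delta\Omega_\delta$ whose center converges in $D$.
\item Up to its exit from a half-disc at its starting point, SLE$_6$ depends neither on its target nor on the domain, outside the closure of this half-disc (locality). Almost surely it first hits the geodesic at an interior point and, by scale invariance, crosses it at once.
\item The hull of full-plane SLE$_6$ stopped on the boundary of a Jordan domain containing $0$ has the law of the hull of Brownian motion stopped there \cite[Section 9]{LSW03}.
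\end{enumerate}
We shall stop lattice paths when the hexagon ahead is untouched and meets the part of the domain outside a half-disc. By (S1) and (S2), the stopped exploration processes converge. So do the remaining domains, and the new tips are again close approximations.

\section{Influence of a hexagon}\label{secinf}
Fix $(\Omega,a,b)$ and a rule of range $\ell$ with $|h|\leq\varepsilon$. A \textit{field} is a function $\lambda:\Omega\to[0,1]$. The walk with field $\lambda$ colors $x$ blue with probability $(1+\lambda(x)h)/2$. All probabilities are affine in each $\lambda(y)$, and we write $\partial_y$ for $\partial/\partial\lambda(y)$. Hexagons where $\lambda=0$ may be colored in advance, provided they count as untouched until the walk meets them.

The \textit{collar} of a set $V\subset\Omega$ consists of its hexagons that can be joined to $\Omega\setminus V$ by at most $\ell+2$ steps in $\Omega$. We treat $V$ as a black box that remembers the colors given to its hexagons and answers queries.

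A \textit{query} declares each hexagon of $\Omega\setminus V$ to be untouched, blue or yellow, and gives a starting edge with up to $\ell$ preceding steps. The starting edge is either the entrance at $a$, or an edge bordering the collar or $\Omega\setminus V$ with blue on its left and yellow on its right. The black box runs the walk from there until the hexagon ahead lies in $\Omega\setminus V$. It answers with the last $\ell$ steps and the state of the collar. If the walk first reaches $b$ or closes a loop, this fact is reported in place of the last steps. Different queries need not be consistent with each other.

A \textit{tester} of $V$ makes a bounded number of queries, adaptively and possibly at random, and then outputs a payoff $X\in[-1,1]$. The \textit{influence} of $y\in V$ is
$$I_\lambda(y;V)=\sup_{\text{testers}}|\partial_y\EE X|.$$
It depends on $\lambda$ only through its restriction to $V$. The view from a hexagon outside $V$ involves $V$ only through the collar and the last $\ell$ steps. A tester can therefore simulate the walk outside $V$. In particular, it can learn all steps of the walk at distance more than $2$ from $V$.

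\begin{lemma}\label{lemprod}
\begin{enumerate}[(i)]
\item If $y\in V\subset U$, then $I_\lambda(y;U)\leq I_\lambda(y;V)\leq\varepsilon$.
\item If $V\ni y$ and $V'\ni y'$ are disjoint subsets of $U$ that avoid its collar, then every tester of $U$ satisfies
$|\partial_y\partial_{y'}\EE X|\leq I_\lambda(y;V)\,I_\lambda(y';V')$.
\end{enumerate}
\end{lemma}
\begin{proof}
A tester of $U$, together with a simulation of $U\setminus V$, is a tester of $V$. The hexagon $y$ is colored at most once, and the probability of blue has derivative at most $\varepsilon/2$ in absolute value. This proves (i).

For (ii) we use backward induction, as for two games played in parallel. After simulating $U\setminus(V\cup V')$ we have a tester that queries both $V$ and $V'$. We may assume it is deterministic. For a sequence $t$ of queries to $V$ and answers, let $\mu(t)$ be $\partial_y$ of the probability that $V$ gives these answers to these queries. Define $\mu'(t')$ for $V'$ in the same way. The probability of a joint transcript is the product of the two probabilities. Hence
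$$|\partial_y\partial_{y'}\EE X|\leq\sum|\mu(t)|\,|\mu'(t')|,$$
where the sum is over the leaves of the decision tree.

Let $W(t)$ be the supremum of $\sum_{\text{leaves}}|\mu|$ over finite decision trees for $V$ alone that continue $t$. Then $W(\emptyset)=I_\lambda(y;V)$ and $W(t)\geq|\mu(t)|$. Moreover, for every next query, $W(t)$ is at least the sum of $W$ over the possible answers. The same holds for the corresponding function $W'$. By induction from the leaves, the part of the above sum that lies below a node $(t,t')$ is at most $W(t)W'(t')$. At the root this is (ii).
\end{proof}

\section{Decay of symmetric influences}\label{secdec}
In this section we prove the following bound. It does not require $h$ to be small.

\begin{proposition}\label{propdec}
For every $K\geq1$ and $\ell$ there is $r_0$ such that the following holds for $r\geq r_0$. Let $h$ be symmetric and let $\Omega\supset B(2Kr)$. Suppose that $\lambda$ vanishes outside $B(r)$ and is invariant under the symmetries of $\cH$ that fix $0$. Then
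$$I_\lambda(0;B(Kr))\leq CK^{-2-c}\,I_\lambda(0;B(r)).$$
\end{proposition}

\subsection{Reduction to four interfaces}
A \textit{quad} $(D;u)$ is a lattice domain with marked points $u_1,\dots,u_4$ in counterclockwise order. Its sides are colored alternately, with blue on the left of a path entering at $u_1$.

The \textit{ring} at scale $s$ consists of the hexagons at distance $2s$ from $0$. The polygon through their centers passes through mid-edges, which we call \textit{terminals}. For $D\supset B(3s)$, let $D^*$ be the annulus between this polygon and $\partial D$. A \textit{pattern} is a planar pairing, in the annulus, of a set of terminals and of four outer points labeled $1,\dots,4$ counterclockwise. It is \textit{through} if all four labeled points are paired with terminals. The interfaces of a fair coloring of $D^*$, including the ring, define a random pattern $\pi(D;u)$.

A \textit{response function at scale $s$} is a function on quads $D\supset B(3s)$ of the form
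$$v(D;u)=\EE\, g(\pi(D;u)),$$
where $|g|\leq1$ and $g$ vanishes on patterns that are not through. By (P1),
\begin{equation}\label{eqfar}
|v(D;u)|\leq CL^{-c}\quad\text{if }D\supset B(Ls).
\end{equation}
We call $v$ \textit{symmetric} if it is invariant under rotation by $\pi/3$ and satisfies $v(\bar D;\bar u_1,\bar u_4,\bar u_3,\bar u_2)=-v(D;u)$, where the bar is complex conjugation.

In the setting of Proposition \ref{propdec}, put
\begin{gather*}
n(s)=I_\lambda(0;B(s)),\qquad v_0(D;u)=\partial_0\PP(\text{the walk from $u_1$ ends at $u_2$}),\\
q(s)=\sup\{|v_0(D;u)|:D\supset B(s)\}.
\end{gather*}

\begin{lemma}\label{lemred}
Let $\ell+3\leq r\leq s\leq Kr$. Then $v_0$ is $n(s)$ times a symmetric response function at scale $s$. Moreover
\begin{equation}\label{eqred}
n(s)\leq C(r/s)^{5/2}n(r)+C\sum_{t}(t/s)^{5/2}q(t),
\end{equation}
where $t$ runs over the numbers $2^jr$ in $[8r,s]$.
\end{lemma}
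\begin{proof}
A through pattern $\pi$ determines the colors of the ring. Start the walk at the terminal paired with $1$ and run it inside the ring. Whenever it leaves by a terminal, move it to the partner of that terminal. Let $g_0(\pi)$ be $\partial_0$ of the probability that it ends at $2$. A tester of $B(s)$ can simulate this, so $|g_0|\leq n(s)$.

Now color $D^*$ in advance. If the pattern is through, the conditional derivative is $g_0(\pi)$. Otherwise the endpoint of the walk is already determined, and the derivative is $0$. Rotation invariance is clear. A reflection maps the walk to the walk in the reflected quad, and exchanges the roles of its two possible endpoints. Their probabilities add up to $1$, so $v_0$ changes sign.

For \eqref{eqred} we may assume $s\geq64r$. Fix a deterministic tester of $B(s)$, and reveal the colors at distance at least $s/2$ from $0$. Follow every interface from there inward, until it returns or the hexagon ahead is in $B(t)$. Start with the largest $t=2^jr\leq s/4$, and halve $t$ until at most four of these paths reach $B(t)$, or until $t=8r$. By (P2), a given value of $t$ is reached with probability at most $C(t/s)^{5/2}$.

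Condition on the revealed colors. If more than four paths remain, we bound the derivative of the payoff by $n(r)$. If at most two remain, all answers are determined and the derivative is $0$. If four remain, the unrevealed component of $0$ is a quad containing $B(t)$, marked by their tips. The tip at which the tester first sends the walk into this quad, if it ever does, is determined. All answers are then functions of which of the two neighboring tips the walk leaves by. So the derivative is at most $2q(t)$.
\end{proof}

\subsection{Limits of response functions}
We write $u_j=f_D(e^{i\theta_j})$ with $\theta$ in
$$\Theta=\{\theta\in\mathbb{R}^4:\theta_1<\theta_2<\theta_3<\theta_4<\theta_1+2\pi\}.$$
Let $\mathcal{D}$ be the set of simply connected domains $D\neq\mathbb{C}$ that contain $4\overline{\DD}$.

\begin{lemma}\label{lemcomp}
Let $v_k$ be response functions at scales $s_k\to\infty$. There are a subsequence and a continuous function $v$ on $\mathcal{D}\times\overline\Theta$ such that $v_k(D_k;u^k)\to v(D,\theta)$ whenever the quads $s_k^{-1}(D_k;u^k)$ converge to $(D,\theta)$.
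\end{lemma}
\begin{proof}
By a diagonal argument it suffices to show that two sequences of quads with the same limit give asymptotically equal values. If $\theta\in\partial\Theta$, one side is joined to the ring with vanishing probability by (P1), so the values tend to $0$.

Let $\theta\in\Theta$. Let $D_k^\sigma\subset D_k$ approximate $s_kf_D((1-\sigma)\DD)$, marked at the angles $\theta$, and use the same colors in both quads. Let $G$ be the following event: for each side $\alpha^\sigma$ of $D_k^\sigma$, every path of its color in $D_k^\sigma$ from $\alpha^\sigma$ to the ring or to the opposite side is joined in that color, outside the ring, to the corresponding side $\alpha$ of $D_k$. We claim that $\liminf_k\PP(G)\to1$ as $\sigma\downarrow0$.

This is the fence argument of \cite{Kes87}. Say $\alpha$ is blue, and measure distances in $\DD$. Fix a neighborhood of $\alpha$ that avoids the ring and the opposite side, and let $Q$ be its intersection with $D_k^\sigma$. Each path in question contains a crossing of $Q$ from $\alpha^\sigma$ to $\partial Q\setminus\partial D_k^\sigma$. Reveal the leftmost such blue crossing, then the leftmost one to its right, and so on. Every blue crossing meets one of these, and their number is tight uniformly in $\sigma$. With probability tending to $1$, none of them ends within $2\sqrt\sigma$ of a marked point. Given one of the others, the hexagons to its right and those of $D_k\setminus D_k^\sigma$ are unrevealed. It is joined to $\alpha$ unless a yellow path of such hexagons crosses the half-annulus of radii $2\sigma$ and $\sqrt\sigma$ around its endpoint. So (P1) proves the claim.

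Suppose $G$ occurs. If the pattern of $D_k^\sigma$ is not through, two opposite sides are joined in the annulus. The same is then true in $D_k$. If the pattern is through, all blue and all yellow connections among the sides and the ring persist in $D_k$. By planarity the two patterns are then equal. In both cases $g$ takes the same value on the two patterns.
\end{proof}

\subsection{The two-point observable}
Put
$$Z(\theta)=\prod_{i<j}\Big(\sin\frac{\theta_j-\theta_i}2\Big)^{1/3},\qquad \Psi_p(\theta)=Z(\theta)\,e^{ip(\theta_1+\theta_2+\theta_3+\theta_4)}.$$
The function $Z$ is familiar from multiple radial SLE \cite{Car03}. Let $\cP$ be the span of the eleven functions $\Psi_p$ with $p\in\frac14\mathbb{Z}$ and $|p|\leq\frac54$. Define
$$\cE(v,t)=\sup_{D\supset B(t)}\ \inf_{\Psi\in\cP}\ \sup_u|v(D;u)-\Psi(\theta)|.$$

\begin{lemma}\label{lemobs}
For every $K\geq3$ and all sufficiently large $s$, every response function at scale $s$ satisfies $\cE(v,Ks)\leq CK^{-2-c}$.
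\end{lemma}
\begin{proof}
We may assume that $K$ is large. By \eqref{eqfar} and Lemma \ref{lemcomp}, it suffices to show that a limit $v(D,\cdot)$ with $D\supset K\DD$ is within $CK^{-2-c}$ of $\cP$. Let $v_k=\EE g_k(\pi)$ be the approximating functions and $D_k$ the approximating domains. We measure lengths in units of $s_k$.

\textit{Step 1. Definition.} Fix $\theta_3<\theta_4<\theta_3+2\pi$ and corresponding points $u_3,u_4$. We move marked points to adjacent boundary mid-edges, which does not change patterns. Let $z_1,z_2$ be two more mid-edges of $D_k^*$, and call these four points \textit{disorders}. Choose $\xi$ uniformly among the sets of half-edges of $D_k^*$ that have odd degree at the disorders and even degree elsewhere, with no constraint at terminals. Equivalently, $\xi$ is the symmetric difference of one such set and the boundary of a uniform set of hexagons. It consists of disjoint arcs and loops. When all disorders lie on $\partial D_k$, these are the percolation interfaces.

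Attach a margin outside $\partial D_k$, with four points $1,\dots,4$ on its outer edge. Join $3$ and $4$ straight to $u_3$ and $u_4$. Join $1$ to $z_1$ by a \textit{tail} that passes over everything it meets, and $2$ to $z_2$ by a tail that passes under everything. We evaluate this diagram by Kauffman's rule \cite{Kau87} with $A=e^{i\pi/3}$. Each crossing is replaced by $A$ times the smoothing that joins each end of the upper strand to the next end counterclockwise, plus $A^{-1}$ times the other smoothing. Closed loops are then erased and $g_k$ is applied. The value has three properties.
\begin{enumerate}[(a)]
\item It is invariant under the Reidemeister moves, because $-A^2-A^{-2}=-A^3=1$. So it depends on the tails only through their homotopy classes in the annulus.
\item If the boundary of a disc meets the diagram twice, the part inside can be replaced by a simple arc. Indeed, $A+A^{-1}=1$, so the weights of its smoothings add up to $1$.
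\item The value is $0$ if some circuit around the annulus meets the diagram fewer than four times. For the same reason, a braid in the margin has only one smoothing that contributes. Its effect is a power of $A$ and a cyclic change of the labels.
\end{enumerate}

Let $\rho$ be a large constant, chosen in Step 3. By the Koebe theorem there is $T=\log f_D'(0)-C$ such that $f_D$ maps $\{|w|\geq e^{-T}\}$ outside $2\rho\DD$ and $\{|w|\leq e^{1-T}\}$ into $C\DD$. Note that $e^{-T}\leq C/K$. For $0\leq\operatorname{Im}\zeta_1\leq T$ and $-T\leq\operatorname{Im}\zeta_2\leq0$, let $F_k(\zeta_1,\zeta_2)$ be the expected value of the diagram with $z_1$ next to $f_{D_k}(e^{i\zeta_1})$ and $z_2$ next to $f_{D_k}(e^{i\bar\zeta_2})$. Real arguments correspond to boundary mid-edges. The real parts record the winding of the tails, normalized so that there is no crossing when $(\zeta_1,\zeta_2,\theta_3,\theta_4)\in\Theta$. Four full turns of a tail restore the labels and give a factor $A^{\pm12}=1$. So $F_k$ has period $8\pi$ in each variable.

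\textit{Step 2. Crossings of $\xi$.} An annulus of radii $r_1<r_2$ that contains no disorder is crossed by two or more strands of $\xi$ with probability at most $C(r_1/r_2)^c$. If it surrounds an even number of disorders, this is (P1).

Suppose the number is odd. By independence, it suffices to find in each dyadic subannulus, with probability at least $c$, a circuit that meets $\xi$ once. Take a small radial rectangle in the subannulus, where $\xi$ is locally a set of percolation interfaces. With probability at least $c$ it has a blue radial crossing. Reveal the leftmost one, $\chi$. By RSW, with probability at least $c$ the unrevealed hexagons contain a path that does not cross $\xi$, starts next to $\chi$ on its right, goes once around the annulus, passes beyond an end of the rectangle, and returns to $\chi$ from the right. Together with a part of $\chi$ it forms a circuit that meets $\xi$ at most twice. By parity it meets $\xi$ exactly once.

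In a half-annulus at the boundary, two crossing strands have a monochromatic crossing between them. By (P1) this has small probability when the modulus is large.

\textit{Step 3. Bounds.} Let $Y$ be the number of strands that cross the annulus of radii $3$ and $\rho$ around $0$. By (P1) we can fix $\rho$ so that $\EE\,64^Y\leq C$. We claim that the value of the diagram is at most $C8^Y$ in modulus.

A loop around the annulus makes the value $0$ by (c). The tails can avoid any loop that surrounds no disorder. Any other loop surrounds both $z_1$ and $z_2$, and is removed by (b). An arc between terminals that stays in $\rho\DD$ does not separate a disorder from $\partial D_k$. There are at most $Y+4$ other arcs. By (c), changing the homotopy class of a tail only changes a phase and the labels. We may thus route each tail to the margin along a shortest path of faces. It then crosses each of these arcs at most once, and the other tail at most once in each face. There are at most $3Y+C$ crossings, which proves the claim. In particular $|F_k|\leq C$.

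Suppose now that $z_1$ and $z_2$ both lie in $C\DD$, or that one does and the other is on $\partial D_k$. If at most one strand crosses the annulus of radii $C$ and $K/2$, some circuit meets $\xi$ and the tails only twice in total, so the value is $0$. Step 2 and the Cauchy--Schwarz inequality give, for such $z_1,z_2$,
\begin{equation}\label{eqF}
|F_k|\leq CK^{-c}.
\end{equation}

\textit{Step 4. Holomorphicity.} To move a disorder by a small amount, take the symmetric difference of $\xi$ with a short path. If only one strand crosses an annulus or half-annulus around this path, the value is unchanged by (a) and (b). By Steps 2 and 3, the $F_k$ are therefore asymptotically equicontinuous where the four disorders are distinct, up to and including the boundary. Let $F$ be a subsequential limit.

Let $m_0,m_1,m_2$ be the mid-edges around an interior vertex, in counterclockwise order, and let $\tau=e^{2\pi i/3}$. As in \cite{KhS21}, we group the configurations with $z_1=m_0,m_1,m_2$ into triples. Each triple arises from a configuration with a disorder at the vertex by switching one half-edge. Let $\Delta_0,\Delta_1,\Delta_2$ be the three values. If the vertex has degree $1$, they are equal. If it has degree $3$, let the tail arrive between the edges of $m_2$ and $m_0$. For $z_1=m_1$ it passes over the strand joining $m_0$ to $m_2$. The two smoothings of this crossing are the other two diagrams, so $\Delta_1=A\Delta_0+A^{-1}\Delta_2$. In both cases
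$$\Delta_0+\tau\Delta_1+\tau^2\Delta_2=0.$$
Thus the discrete integral of $F_k$ in $z_1$ around every dual triangle vanishes. By Morera's theorem $F$ is holomorphic in $\zeta_1$. For the lower tail $A$ and $A^{-1}$ are exchanged. So $F$ is antiholomorphic in $z_2$, that is, holomorphic in $\zeta_2$.

\textit{Step 5. Boundary values.} The set $\Theta$ is a fundamental domain for the group generated by the permutations of the coordinates and by the translations that add $2\pi$ to one coordinate and subtract it from another. Extend $\Phi=v(D,\cdot)/Z$ to an invariant function on $\mathbb{R}^4$. It is locally integrable. It is also invariant under adding $2\pi$ to all coordinates.

Let $\widetilde Z$ be the analytic continuation of $Z$ to $\operatorname{Im}\zeta_1\geq0\geq\operatorname{Im}\zeta_2$. It has period $8\pi$ in both variables. We claim that
\begin{equation}\label{eqbv}
F=\Phi\widetilde Z\quad\text{for real }\zeta_1,\zeta_2.
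\end{equation}
This is true on $\Theta$ by definition. In general the tails form a braid in the margin. By (c), $F$ is a phase times the value of $v$ at the point of $\Theta$ in the same orbit. When the disorder of an upper strand passes that of a lower strand counterclockwise, the surviving smoothing has weight $A^{-1}=e^{-i\pi/3}$. At the same time the difference of the two arguments, upper minus lower, increases through a multiple of $2\pi$ on the boundary of the upper half-plane. The corresponding factor of $\widetilde Z$ also gains the phase $e^{-i\pi/3}$. This proves \eqref{eqbv}.

\textit{Step 6. Fourier coefficients.} By its invariances, $\Phi$ has frequencies $\mathbf{p}\in(\frac14\mathbb{Z})^4$ with all $p_i-p_j\in\mathbb{Z}$, and $\widehat\Phi(\mathbf{p})$ is symmetric in $\mathbf{p}$. Assume that $p_1$ is the smallest coordinate and $p_2$ the largest.

In the integral for $\widehat\Phi(\mathbf{p})$, replace $\Phi$ by $F/\widetilde Z$. Shift $\zeta_1$ to height $T$. Then shift $\zeta_2$ to height $-T'$ with $T'<T$, and let $T'\uparrow T$. The disorders do not meet inside the domain, and the boundary singularities are integrable. On the new contours $|\widetilde Z|\geq ce^T|\sin\frac{\theta_4-\theta_3}2|^{1/3}$. If we shift only one of the two variables, $|\widetilde Z|$ is at least $ce^{T/2}$ times a function of the other three with integrable inverse. Hence \eqref{eqF} gives
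$$|\widehat\Phi(\mathbf{p})|\leq CK^{-c}e^{-T\nu(\mathbf{p})},\qquad \nu(\mathbf{p})=\max\big\{1+p_2-p_1,\ \tfrac12-p_1,\ \tfrac12+p_2\big\}.$$
We have $\nu(\mathbf{p})\geq2$ unless all coordinates are equal to some $p$ with $|p|\leq\frac54$. The number of $\mathbf{p}$ with $\nu(\mathbf{p})\leq j$ is polynomial in $j$. So the coefficients with $\nu\geq2$ have total modulus at most $CK^{-c}e^{-2T}\leq CK^{-2-c}$. Since $Z\leq1$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{propdec}}
The eleven remaining coefficients may depend on the shape of $D$. The next lemma controls them in the symmetric case.

\begin{lemma}\label{lemrig}
For every $\kappa>0$ there is $C_\kappa$ such that, for all sufficiently large $s$, every symmetric response function at scale $s$ satisfies
$$|v(D;u)|\leq\kappa+C_\kappa\,\cE(v,3s)\quad\text{whenever }D\supset B(8s).$$
\end{lemma}
\begin{proof}
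Suppose not. Then \eqref{eqfar} and Lemma \ref{lemcomp} give a symmetric limit of the form
$$v(D,\theta)=\sum_{|p|\leq5/4}c_p(D)\Psi_p(\theta),\qquad D\in\mathcal{D},$$
that is nonzero for some $D\supset6\DD$. The $c_p$ are continuous.

Explore a quad from $u_1$ until the path leaves a small half-disc. The remaining quad has the same pattern. By (S1) and (S2), $v(D,\theta)$ is therefore the mean of its value after running SLE$_6$ out of this half-disc. This holds for smooth $D$, and then for all $D\in\mathcal{D}$ by continuity. We iterate and let the half-discs shrink. It follows that $v(D_t,\theta(t))$ is a martingale along radial SLE$_6$ aimed at $0$, stopped before leaving $\mathcal{D}\times\Theta$. Here $f_{D_t}'(0)=e^{-t}f_D'(0)$ and
$$d\theta_1=\sqrt6\,dB_t,\qquad d\theta_j=w_j\,dt,\qquad w_j=\cot\frac{\theta_j-\theta_1}2\quad(j=2,3,4).$$

Let $w=w_2+w_3+w_4$. We use the identity $(w_j-w_k)\cot\frac{\theta_j-\theta_k}2=-1-w_jw_k$ to compute
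\begin{align*}
3\,\partial_{\theta_1}^2\Psi_p/\Psi_p&=3\big(ip-\tfrac16w\big)^2-\tfrac14\sum_j(1+w_j^2),\\
\sum_jw_j\,\partial_{\theta_j}\Psi_p/\Psi_p&=ipw+\tfrac16\sum_jw_j^2-\tfrac16\sum_{j<k}(1+w_jw_k).
\end{align*}
The sum of the right sides is $-x_p$, where $x_p=\frac54+3p^2$. Hence $N_p=e^{x_pt}\Psi_p(\theta(t))$ satisfies $dN_p=\sqrt6\,(ip-\frac16w)N_p\,dB_t$. Put $b_p(t)=e^{-x_pt}c_p(D_t)$. Then $\sum_pb_pN_p$ is a martingale for every initial triple $(\theta_2,\theta_3,\theta_4)$, and the $b_p$ do not depend on this triple.

Choose eleven nearby triples with distinct sums. The resulting linear system for the $b_p$ has a Vandermonde matrix, up to nonzero factors. So, up to a positive stopping time, the $b_p$ are It\^o processes, $db_p=\alpha_p\,dB_t+\beta_p\,dt$. The drift of $\sum_pb_pN_p$ vanishes:
$$\sum_pN_p\Big(\beta_p+\sqrt6\,\alpha_p\big(ip-\tfrac16w\big)\Big)=0.$$
For almost every $t$, this holds simultaneously for a countable dense set of nearby triples, and hence on an open set of triples. On such a set $w$ and $\theta_2+\theta_3+\theta_4$ can be varied independently. Dividing by $Z$, we get first $\alpha_p=0$ and then $\beta_p=0$. We can restart with new triples at the stopping time. Thus $c_p(D_t)f_{D_t}'(0)^{x_p}$ is constant for as long as $D_t\in\mathcal{D}$.

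Brownian motion has full support and the $c_p$ are continuous. So the same quantity is constant along every radial Loewner chain in $\mathcal{D}$ with a continuous driving function. Let $D\supset6\DD$, and slit it along a simple curve that runs to the circle of radius $5$ and then almost all the way around it. We find that $c_p(D)$ is a multiple of $c_p(5\DD)$.

Rotation by $\pi/3$ multiplies $\Psi_p$ by $e^{4\pi ip/3}$, so $c_p(5\DD)=0$ for $0<|p|\leq\frac54$. Reflection preserves $\Psi_0$ and changes the sign of $v$, so $c_0(5\DD)=0$. Therefore $v(D,\cdot)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propdec}]
Take $c<1/2$ in Lemma \ref{lemobs}. Let $m$ be the maximum of $(s/r)^{2+c}n(s)$ over $s=2^jr\in[r,Kr]$. We apply Lemma \ref{lemrig} to $v_0$ at scale $t/8$, and Lemma \ref{lemobs} to $v_0$ at scale $r$. For $t=2^jr\in[8r,Kr]$ and large $r$, this gives
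$$q(t)\leq\kappa\,n(t/8)+C_\kappa\,\cE(v_0,3t/8)\leq C\big(\kappa m+C_\kappa n(r)\big)(r/t)^{2+c}.$$
By \eqref{eqred}, $m\leq Cn(r)+C\kappa m+CC_\kappa n(r)$. Choosing $\kappa$ with $C\kappa\leq1/2$, we get $m\leq Cn(r)$. Since $n$ is decreasing, the proposition follows.
\end{proof}

\section{Convergence of the chordal walk}\label{secchord}
Proposition \ref{propdec} does not apply near $\partial\Omega$ or where the field is not constant. We first show that these places are rarely pivotal. We then prove Theorem \ref{thm1} by induction on scales.

\subsection{Pivotal sets}
Fix $z$ and $r\leq R$. An \textit{$r$-family} is a family $\cV$ of connected sets of hexagons in $B(z,2R)$, of diameter at most $100r$, such that each box of radius $r$ meets at most $C$ of them.

\begin{lemma}\label{lemquad}
Let $U$ be a lattice domain with four consecutive sides $\alpha_0,\dots,\alpha_3$, where $\alpha_0$ lies outside $B(z,3R)$. Let the colors be fixed outside $B(z,3R)$, and fair and independent inside. Say that $V\subset U$ is \textup{decisive} if there is a yellow crossing from $\alpha_0$ to $\alpha_2$ when $V$ is made yellow, and none when $V$ is made blue. If $\cV$ is an $r$-family of subsets of $U$, each with an edge on $\partial U$, then
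$$\sum_{V\in\cV}\PP(V\text{ is decisive})\leq C(r/R)^c.$$
\end{lemma}
\begin{proof}
We may assume that $R/r$ is large. Color $\alpha_0,\alpha_2$ yellow and $\alpha_1,\alpha_3$ blue. Let $r\leq L\leq R/2$, and call $V$ \textit{close} to a side if a path in $U$ of diameter at most $L$ joins them. Fix two adjacent sides $\alpha,\alpha'$. We claim that the sets that touch $\alpha$ and are not close to $\alpha'$ contribute at most $C(r/L)^c$.

Run the exploration process $\gamma$ from the corner between the other two sides, until it reaches $\alpha\cup\alpha'$. Suppose that the hexagon ahead is in such a set $V$ for the first time. Join the tip to $\alpha$ by a curve in $V$. This curve and the past of $\gamma$ cut $U$ into two parts. In each part the explored hexagons, and the boundary away from $\alpha\cup\alpha'$, have a single color. If $\gamma$ later crosses an annulus around $V$, it does so in one of these parts. The hexagons of the other color along this crossing form an arm that was unexplored when $V$ was reached. By (P1), with conditional probability at least $1/2$, $\gamma$ stops before moving a distance $Cr$, and so reaches only boundedly many more sets. The expected number of such sets reached by $\gamma$ is therefore at most $C$.

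Since $\gamma$ determines the crossing, it reaches every decisive $V$. A decisive $V$ also has an arm to $\alpha'$ in the color of $\alpha'$. This arm avoids the hexagons of its color that were explored before $V$ was reached, because those are joined outside $V$ to the side opposite $\alpha'$. Its conditional probability is at most $C(r/L)^c$. This proves the claim.

No set is close to $\alpha_0$. So the claim covers all sets except those that touch $\alpha_2$ and are close to both $\alpha_1$ and $\alpha_3$. Each of these lies in a connected set of diameter at most $CL$ that touches the three sides $\alpha_1,\alpha_2,\alpha_3$. By planarity any two such connected sets intersect. Hence there are at most $C(L/r)^2$ exceptional sets. Each is decisive with probability at most $C(r/R)^c$, since it needs an arm to $\alpha_0$. Now take $L/r=(R/r)^{c/3}$.
\end{proof}

For $y\in\Omega\cap B(z,R)$, let $\Omega_y(z,R)$ be the component of $y$ in $\Omega\cap B(z,R)$. It is a lattice domain. Let $V\subset\Omega\cap B(z,2R)$ be connected, and let $U$ be the component of $\Omega\cap B(z,4R)$ that contains it. A \textit{door} is an edge of $\partial U\setminus\partial\Omega$.

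In a fair coloring, call $V$ \textit{pivotal} if it can be recolored so that one of its hexagons has four arms of alternating colors in $U$, each ending at a door or at an edge of $\partial\Omega$ of its own color. Arms may be empty. This event depends only on the colors outside $V$. If $V$ is not pivotal, then changing its hexagons one at a time shows that its colors do not affect how the interfaces in $U$ pair up their endpoints.

A \textit{grid of mesh $R$} is a union of lines of the triangular lattice that cut the plane into equilateral triangles of side $R$. Suppose that $z$ is a vertex of such a grid and $R=Mr$, where $M\geq100$ is an even integer. Refine the grid to mesh $r$. A vertex $z_1\in B(z,R+r)$ of the fine grid is \textit{bad} if $B(z_1,30r)$ meets the coarse grid or is not contained in $\Omega$. Let $p(z_1)$ be the largest probability that a given component of $\Omega\cap B(z_1,30r)$ is pivotal.

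\begin{lemma}\label{lembad}
For every $(\Omega,a,b)$ we have $\sum_{z_1\text{ bad}}p(z_1)\leq CM^{-c}$.
\end{lemma}
\begin{proof}
We first show that every $r$-family of subsets of $\Omega$, each with an edge on $\partial\Omega$, satisfies
\begin{equation}\label{eqbd}
\sum_{V\in\cV}\PP(V\text{ is pivotal})\leq C(r/R)^c.
\end{equation}
Reveal the colors outside $B(z,3R)$. For each $U$, consider the monochromatic clusters of $U\setminus B(z,3R)$ that join $B(z,3R)$ to a door. Let $Y_U$ be their number, and mark one door on each. Mark two more points of $\partial U$ that separate the blue edges of $\partial U\cap\partial\Omega$ from the yellow ones. This is possible because $\partial\Omega$ has only two arcs.

Let $V$ be pivotal. For the same reason, its four arms cannot all end on $\partial\Omega$. Prolong those that end at doors, within their clusters, to marked doors. Let $\alpha_0$ be one of these doors. Let $\alpha_2$ be the marked door at which the opposite arm ends, or else the arc between consecutive marks on which it ends. The other two arms end outside $\alpha_0\cup\alpha_2$ and separate these two sides. So $V$ is decisive for $(\alpha_0,\alpha_2)$, possibly with the colors exchanged. There are at most $CY_U^2$ such choices, and they depend only on the revealed colors. By (P1), $\EE(\sum_UY_U)^2\leq C$. So \eqref{eqbd} follows from Lemma \ref{lemquad}.

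The vertices with $B(z_1,30r)\not\subset\Omega$ are covered by \eqref{eqbd}. For any other bad vertex, let $L$ be the largest number $2^jr\leq R/100$ with $B(z_1,L)\subset\Omega$. Let $\tilde z$ be a vertex nearest to $z_1$ in a fixed grid of mesh $L$, and put $\widetilde V=\Omega_{z_1}(\tilde z,4L)$. Suppose $L\geq64r$ and $B(z_1,30r)$ is pivotal. Then $\widetilde V$ is pivotal, and four alternating arms cross $B(z_1,L)\setminus B(z_1,30r)$. These two events are independent. If $L<64r$, we use $\widetilde V=\Omega_{z_1}(z_1,64r)$ instead and omit the arms.

Each $\widetilde V$ arises from at most $CL/r$ vertices $z_1$, because these lie along the coarse grid. For fixed $L$ the sets $\widetilde V$ form a $2L$-family, since each contains a box of radius $L$. They touch $\partial\Omega$ unless $L$ has its largest possible value, in which case there are boundedly many. By (P2) and \eqref{eqbd}, the remaining sum is at most
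$$\sum_LC\,(L/r)\,(r/L)^{9/8}\,(L/R)^c\leq CM^{-c'}.\eqno\qedhere$$
\end{proof}

\subsection{The induction on scales}
A field is \textit{regular} for a grid if it takes equal values at any two adjacent hexagons of $\Omega$ that are not on the grid. For a symmetric rule with $|h|\leq\varepsilon$, define
$$S(R)=\sup\sum_{y\in\Omega\cap B(z,R)}I_\lambda\big(y;\Omega_y(z,10R)\big),\qquad J(R)=\sup I_\lambda\big(y;B(y,R)\big).$$
The first supremum is over all $(\Omega,a,b)$, all $z$, and all fields regular for the grid of mesh $R$ with vertex $z$. The second is over all $\Omega\supset B(y,2R)$ and all constant fields.

\begin{lemma}\label{lemrec}
Let $R=Mr$, with $r$ large enough in terms of $M$ and $\ell$. Then
\begin{align}
J(R)&\leq\big(CM^{-2-c}+CM^2S(r)\big)J(r),\label{eqJ}\\
S(R)&\leq CR^2J(r)+\big(CM^{-c}+CM^4S(r)\big)S(r).\label{eqS}
\end{align}
\end{lemma}
\begin{proof}
We begin with \eqref{eqS}. For $y\in\Omega\cap B(z,R)$, choose a vertex $z_1$ of the fine grid with $y\in B(z_1,r)$. Put
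$$U=\Omega_y(z,10R),\qquad V_0=\Omega_y(z_1,10r),\qquad V_1=\Omega_y(z_1,30r).$$
If $z_1$ is not bad, then $I_\lambda(y;U)\leq J(r)$ by Lemma \ref{lemprod}(i). These hexagons give the first term.

If $z_1$ is bad, we turn the field off on $E=(U\cap B(z,5R))\setminus V_1$. The fields $\lambda_t=(1-t1_E)\lambda$, $0\leq t\leq1$, are regular for the fine grid. For $y'\in E$, choose a vertex $z'$ of the fine grid with $y'\in B(z',r)$, and put $V'=\Omega_{y'}(z',10r)$. This set is connected and has diameter at most $20r$. If it met $V_0$, it would be contained in $V_1$, which is impossible since $y'\notin V_1$. So Lemma \ref{lemprod}(ii) applies. For every tester of $U$,
$$\Big|\frac{d}{dt}\,\partial_y\EE_{\lambda_t}X\Big|\leq I_\lambda(y;V_0)\sum_{y'\in E}I_{\lambda_t}(y';V')\leq CM^2S(r)\,I_\lambda(y;V_0).$$
Integrating over $t$ and using Lemma \ref{lemprod}(i), we get
\begin{equation}\label{eqoff}
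I_\lambda(y;U)\leq I_{\lambda_1}\big(y;\Omega_y(z,5R)\big)+CM^2S(r)\,I_\lambda(y;V_0).
\end{equation}

The field $\lambda_1$ vanishes on $\Omega_y(z,5R)\setminus V_1$, so we may color this set in advance. If $V_1$ is not pivotal, all answers to the tester are determined. Otherwise we bound the conditional derivative by $I_\lambda(y;V_1)\leq I_\lambda(y;V_0)$. Hence
$$I_\lambda(y;U)\leq\big(p(z_1)+CM^2S(r)\big)I_\lambda(y;V_0).$$
For fixed $z_1$ the sum of $I_\lambda(y;V_0)$ over $y$ is at most $S(r)$. There are at most $CM^2$ vertices $z_1$. So Lemma \ref{lembad} gives \eqref{eqS}.

For \eqref{eqJ}, use the grid of mesh $r$ with vertex $y$. Take $U=B(y,R)$, $V_0=B(y,10r)$ and $E=B(y,R/2)\setminus B(y,30r)$. The proof of \eqref{eqoff} gives
$$I_\lambda(y;B(y,R))\leq I_{\lambda_1}(y;B(y,R/2))+CM^2S(r)J(r).$$
On $B(y,R/2)$ the field $\lambda_1$ is symmetric about $y$ and vanishes outside $B(y,30r)$. By Proposition \ref{propdec} the first term is at most $CM^{-2-c}J(r)$.
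\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $C,c$ be the constants of Lemma \ref{lemrec}. Fix $M$ with $CM^{-c}\leq1/8$. Then fix $R_0=R_0(\ell)$ so large that the lemma applies for $r\geq R_0$. Put
$$R_k=M^kR_0,\qquad H_k=S(R_k)+4CM^2R_k^2J(R_k).$$
If $CM^4H_k\leq1/8$, then \eqref{eqJ} and \eqref{eqS} give
$$R_{k+1}^2J(R_{k+1})\leq\tfrac14R_k^2J(R_k),\qquad S(R_{k+1})\leq CM^2R_k^2J(R_k)+\tfrac14S(R_k),$$
and hence $H_{k+1}\leq H_k/2$. By Lemma \ref{lemprod}(i), $H_0\leq C_\ell\,\varepsilon$. We choose $\varepsilon_\ell$ so that $CM^4H_0\leq1/8$ whenever $\varepsilon\leq\varepsilon_\ell$. Then for all $k$,
\begin{equation}\label{eqSdec}
S(R_k)\leq C_\ell R_k^{-\beta},\qquad \beta=\log2/\log M.
\end{equation}

We may assume that $N$ is large. Let $R=R_k$ be within a factor $M$ of $N^{1-\beta/4}$. Partition the hexagons into rhombi of side $100R$ along a grid of mesh $R$. Divide the rhombi into four classes according to the parities of their two coordinates. We pass from $\lambda\equiv1$ to $\lambda\equiv0$ in four stages, decreasing the field linearly on one class at each stage. All these fields are regular for the grid.

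At a given stage, call the \textit{record} of the walk the sequence of its steps at distance more than $20R$ from the current class. If $y$ is in this class and $y\in B(z,R)$, a tester of $\Omega_y(z,10R)$ can learn the record. By \eqref{eqSdec}, the laws of the record before and after the stage differ in total variation by at most
$$C(N/R)^2S(R)\leq C_\ell N^{-\beta/4}.$$
Suppose two walks have the same record. Their omitted pieces have the same endpoints, and each piece stays within $20R+1$ of a single rhombus. So the two walks are at $d_\Omega$-distance at most $CR$. Composing the four couplings proves the theorem with $\eta=\beta/4$. \qed

Corollary \ref{cor1} follows from Theorem \ref{thm1} and the convergence of $\gamma^0$ \cite{CN07}.

\section{Convergence of the full-plane walk}\label{secfull}
As in \cite{Wer07,Jia14}, we cut the walk into chordal pieces. These run in rough domains made by the walk itself, which is why Theorem \ref{thm1} was proved uniformly over all domains.

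\begin{proof}[Proof of Theorem \ref{thm2}]
Fix a small $\sigma>0$. Run the walk on $\delta\cH$ until the hexagon ahead meets the circle of radius $\sigma$. Let $G_\delta$ be the unbounded component of the untouched hexagons, and let $a_\delta$ be the tip. Along a subsequence, $(G_\delta,a_\delta)$ converges in law, with base point $\infty$, to some $(G,a)$ with $\mathbb{C}\setminus G\subset\sigma\overline{\DD}$. We may assume that the convergence is almost sure. The tips are close approximations, because the exterior of the circle is untouched.

Take two nested half-discs of $G_\delta$ at $a_\delta$, of fixed small conformal sizes as seen from $\infty$. Let $\delta\Omega_\delta$ be the union of the hexagons that meet the larger one, with holes filled. Let $b_\delta$ be near the middle of its geodesic. Continue the walk until the hexagon ahead is untouched and meets the part of $G_\delta$ outside the smaller half-disc.

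Until then the walk does not separate $b_\delta$ from $\infty$, so its forced turns are those of the chordal walk in $\Omega_\delta$. By the Beurling estimate the views are also the same when $\delta$ is small. This piece is therefore a stopped chordal $h$-walk with a prescribed past. By Theorem \ref{thm1}, it can be coupled with the exploration process so that their rescaled $d_{\Omega_\delta}$-distance tends to $0$ in probability. Their images in $\DD$ are then close as well. By (S1) and (S2), the piece converges to radial SLE$_6$ in $G$ from $a$ to $\infty$, stopped on leaving the smaller half-disc.

The new domains converge and the new tips are close approximations, so we can repeat the argument. In the limit the pieces add independent, identically distributed, positive amounts to the logarithm of the capacity. By the Markov property they make up an entire radial SLE$_6$ in $G$.

We now let $\sigma\downarrow0$, arguing as in \cite[Section 5]{Jia14}. Parametrize this radial SLE$_6$ so that its hull has capacity $e^t$ at time $t$. It starts at a time at most $\log\sigma$. At time $t_0=\frac12\log\sigma$ its driving point is uniform on the circle, up to a total variation error that vanishes with $\sigma$. So with probability tending to $1$ we can give it the same driving function as a full-plane SLE$_6$ from time $t_0$ on. Before $t_0$ both curves lie in $4e^{t_0}\overline{\DD}$. Their inverse Loewner maps at time $t_0$ are both within $Ce^{t_0}$ of $w\mapsto e^{t_0}w$ \cite[Proposition 3.30]{Law05}. Hence the two curves are within $C\sqrt\sigma$ of each other.

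It remains to check that full-plane SLE$_6$ leaves $\overline D$ as soon as it hits $\partial D$, so that stopping on $\partial D$ is almost surely continuous. Brownian motion has this property. Apply (S3) to $D$ and to Jordan domains decreasing to $\overline D$. The capacities of the SLE$_6$ hull at the hitting time of $\partial D$ and at the exit time of $\overline D$ then have the same law. Since they are ordered, the two times agree almost surely.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The hitting point is the only point of the stopped hull on $\partial D$. The corollary thus follows from Theorem \ref{thm2} and (S3).
\end{proof}

\begin{thebibliography}{IWWZ13}
\bibitem[BCL10]{BCL10} I. Binder, L. Chayes and H. K. Lei, On convergence to SLE$_6$, I and II, \textit{J. Stat. Phys.} 141 (2010); arXiv:1004.4673, 1004.4676.
\bibitem[CN07]{CN07} F. Camia and C. M. Newman, Critical percolation exploration path and SLE$_6$: a proof of convergence, \textit{Probab. Theory Related Fields} 139 (2007), 473--519.
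\bibitem[CNS02]{CNS02} F. Camia, C. M. Newman and V. Sidoravicius, Cardy's formula for some dependent percolation models, \textit{Bull. Braz. Math. Soc.} 33 (2002), 147--156.
\bibitem[Car03]{Car03} J. Cardy, Stochastic Loewner evolution and Dyson's circular ensembles, \textit{J. Phys. A} 36 (2003), L379--L386.
\bibitem[Dai16]{Dai16} Y. Dai, The exit distribution for smart kinetic walk with symmetric and asymmetric transition probability, arXiv:1611.09779.
\bibitem[DGLZ24]{DGLZ24} H. Du, Y. Gao, X. Li and Z. Zhuang, Sharp asymptotics for arm probabilities in critical planar percolation, \textit{Comm. Math. Phys.} 405 (2024).
\bibitem[Fen20]{Fen20} P. Fendley, Integrability and braided tensor categories, arXiv:2008.02292.
\bibitem[Feng26]{Feng26} Y. Feng, A heuristic derivation of Cardy's formula for the high-temperature Ising model, arXiv:2611.35535.
\bibitem[GPS13]{GPS13} C. Garban, G. Pete and O. Schramm, Pivotal, cluster, and interface measures for critical planar percolation, \textit{J. Amer. Math. Soc.} 26 (2013), 939--1024.
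\bibitem[IWWZ13]{IWWZ13} Y. Ikhlef, R. Weston, M. Wheeler and P. Zinn-Justin, Discrete holomorphicity and quantized affine algebras, arXiv:1302.4649.
\bibitem[Jia14]{Jia14} J. Jiang, Exploration processes and SLE$_6$, arXiv:1409.6834.
\bibitem[Kar18]{Kar18} A. Karrila, Limits of conformal images and conformal images of limits for planar random curves, arXiv:1810.05608.
\bibitem[Kau87]{Kau87} L. H. Kauffman, State models and the Jones polynomial, \textit{Topology} 26 (1987), 395--407.
\bibitem[KS17]{KS17} A. Kemppainen and S. Smirnov, Random curves, scaling limits and Loewner evolutions, \textit{Ann. Probab.} 45 (2017), 698--779.
\bibitem[Ken14]{Ken14} T. Kennedy, The smart kinetic self-avoiding walk and Schramm--Loewner evolution, arXiv:1408.6714.
\bibitem[Kes87]{Kes87} H. Kesten, Scaling relations for 2D-percolation, \textit{Comm. Math. Phys.} 109 (1987), 109--156.
\bibitem[KhS21]{KhS21} M. Khristoforov and S. Smirnov, Percolation and $O(1)$ loop model, arXiv:2111.15612.
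\bibitem[KL85]{KL85} K. Kremer and J. W. Lyklema, Indefinitely growing self-avoiding walk, \textit{Phys. Rev. Lett.} 54 (1985), 267--269.
\bibitem[Law05]{Law05} G. F. Lawler, \textit{Conformally Invariant Processes in the Plane}, Amer. Math. Soc., 2005.
\bibitem[LSW03]{LSW03} G. F. Lawler, O. Schramm and W. Werner, Conformal restriction: the chordal case, \textit{J. Amer. Math. Soc.} 16 (2003), 917--955.
\bibitem[Nol08]{Nol08} P. Nolin, Near-critical percolation in two dimensions, \textit{Electron. J. Probab.} 13 (2008), 1562--1623.
\bibitem[OAI26]{OAI26} OpenAI, Cardy's formula for critical Poisson--Voronoi percolation, preprint, September 2026, github.com/openai/math.
\bibitem[Sch00]{Sch00} O. Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, \textit{Israel J. Math.} 118 (2000), 221--288.
\bibitem[Smi01]{Smi01} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, \textit{C. R. Acad. Sci. Paris S\'er. I Math.} 333 (2001), 239--244.
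\bibitem[SW01]{SW01} S. Smirnov and W. Werner, Critical exponents for two-dimensional percolation, \textit{Math. Res. Lett.} 8 (2001), 729--744.
\bibitem[WT85]{WT85} A. Weinrib and S. A. Trugman, A new kinetic walk and percolation perimeters, \textit{Phys. Rev. B} 31 (1985), 2993--2997.
\bibitem[Wer07]{Wer07} W. Werner, Lectures on two-dimensional critical percolation, arXiv:0710.0856.
\end{thebibliography}

\end{document}
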